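\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem*{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Pell's equation and homogeneous approximation]{Pell's equation, partitions of unity and Kro\'o's conjecture on homogeneous approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Kro\'o's conjecture: on the boundary $S$ of an arbitrary origin-symmetric convex body of $\R^n$, every continuous function $f$ is a uniform limit of sums of two homogeneous polynomials. With degrees $t$ and $t+1$, the error is at most $C(\omega(f,1/t)+\Vert f\Vert_S/\log t)$, where $C$ depends only on $n$. We next show that the order $1/\log t$ is exact, already for $f=1$, whenever $S$ has a non-smooth point. The proof involves a partition of unity by sums of squares, resembling Lasserre's reading of Pell's equation. Such a partition is used to glue local approximations of the constant $1$, each built in coordinates supplied by a $\log\det$ optimization problem on a cap of the polar body. As consequences, $S$ carries an asymptotic Pell's equation, and every norm on $\R^n$ is within a factor $1+O(1/(t\log t))$ of the $2t$-th root of a sum of squares of forms of degree $t$.
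\end{abstract}

\maketitle

\section{Introduction}

Our first aim is to prove the Weierstrass theorem for \emph{homogeneous} polynomials (forms) on every origin-symmetric convex surface $S\subset\R^n$, as conjectured by Kro\'o (see \cite{benko-kroo}), and to determine the worst-case rate of approximation.

Our second aim is to show how this question is connected with the point of view of Lasserre \cite{lasserre}. There, Pell's equation is read as a decomposition of the constant $1$ into weighted sums of squares (SOS), one decomposition for each degree, and Christoffel functions enter through the optimality conditions of a $\log\det$ problem. Approximation by forms is not considered in \cite{lasserre}.

\subsection{A motivating example}
The Chebyshev polynomials $T_t$ and $U_t$ of the first and second kind satisfy Pell's equation
\begin{equation}\label{pell}
T_t(s)^2+(1-s^2)\,U_{t-1}(s)^2\,=\,1\,,\qquad t\geq1\,.
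\end{equation}
On the unit circle, with $s=x_1$, this reads
\[
\big(\mathrm{Re}\,(x_1+ix_2)^t\big)^2+\big(\mathrm{Im}\,(x_1+ix_2)^t\big)^2\,=\,1\,.
\]
So on the circle the constant $1$ is an SOS form of degree $2t$, for every $t$. Multiplication by such a form raises the degree without changing any value. Hence every even polynomial agrees on the circle with a form, and even forms are dense among even continuous functions.

Now replace the circle with the boundary of the square $[-1,1]^2$. No exact identity is possible, because the only form of degree $2t$ equal to $1$ on the side $x_1=1$ is $x_1^{2t}$. The form $x_1^{2t}+x_2^{2t}$ is close to $1$ on most of the boundary, but it equals $2$ at the corners. For even $t$, the corrected form $x_1^{2t}+x_2^{2t}-x_1^tx_2^t$ equals $1$ at the corners, but it drops to $3/4$ at a distance of order $1/t$ from them.

Thus the difficulty is already present for the constant function, and it sits at scale $1/t$ near the singular points. A general convex surface may have a dense set of singular points, with normal cones of many shapes. We therefore need a local construction that is uniform over all points of all surfaces, and a polynomial partition of unity at scale $1/t$.

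\subsection{Contribution}
Let $K=-K\subset\R^n$, $n\geq2$, be compact and convex with nonempty interior, let $S:=\partial K$, and let $\cH_t$ be the space of real forms of degree $t$. A form is even or odd, so two forms are needed to approximate a general function.

\begin{conj}[Kro\'o]
For every continuous $f:S\to\R$ there are $h_t\in\cH_t$ such that $h_t+h_{t+1}\to f$ uniformly on $S$.
\end{conj}

For $n=2$ the conjecture was proved independently by Benko and Kro\'o \cite{benko-kroo} and by Varj\'u \cite{varju}, using weighted potential theory. In higher dimension it was proved for polytopes and for $C^2$ surfaces of positive curvature in \cite{varju}, and for $C^{1+\varepsilon}$ surfaces in \cite{benko-kroo}. Kro\'o and Szabados \cite{ks-regular} proved it for surfaces with a unique supporting hyperplane at each point, and they obtained Jackson-type estimates under smoothness assumptions on $S$ \cite{ks-jackson}. Totik \cite{totik} gave an elementary treatment of the planar and smooth cases. The general case is recorded as open in the survey \cite{kroo-survey}, the most recent account known to us.

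(i) We prove the conjecture for every $K$ and every $n$. More precisely, if $f$ has the parity of $t$, then
\begin{equation}\label{intro-rate}
\inf_{h\in\cH_t}\Vert f-h\Vert_S\,\leq\,C\,\Big(\omega(f,1/t)+\frac{\Vert f\Vert_S}{\log t}\Big)\,,
\end{equation}
where $\omega$ is the modulus of continuity and $C$ depends on $n$ but not on $K$.

(ii) We show that the logarithmic term is necessary. If $S$ has two supporting hyperplanes at some point, then the distance from $1$ to $\cH_{2t}$ is of exact order $1/\log t$. We are not aware of an earlier determination of this rate, even for the square.

(iii) We obtain on every $S$ an asymptotic version of the generalized Pell's equation of \cite{lasserre}. It implies that every norm is within a factor $1+C/(t\log t)$ of $p^{1/2t}$ for some SOS form $p$ of degree $2t$, and this order is optimal. Barvinok \cite{barvinok} obtained the factor $\binom{n+t-1}{t}^{1/2t}$, which for fixed $n$ is $1+\Theta((\log t)/t)$. His bound is also useful when $n$ grows, a regime that we do not address.

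Our decomposition of the constant $1$ into SOS in each degree, and our use of $\log\det$ problems, have parallels in \cite{lasserre}, from which we take the formulation of (iii) in terms of Christoffel functions. Gluing local approximations built from tangent hyperplanes is the method of \cite{benko-kroo} for smooth surfaces. Our main new step, Proposition \ref{local}, replaces the tangent hyperplane with a whole cap of the polar body and needs no smoothness. The other classical tools are credited where they are used.

\section{Main result}

\subsection{Notation and definitions}
Write $|x|$ for the Euclidean norm and $N(x)$ for the norm with unit ball $K$. The polar body $K^\circ:=\{y:\la y,x\ra\leq1\ \forall x\in K\}$ is again a symmetric convex body, and
\[
N(x)\,=\,\max_{y\in K^\circ}\,\la y,x\ra\,.
\]
For $f$ in the space $\mathscr{C}(S)$ of real continuous functions on $S$, let $\Vert f\Vert_S:=\max_S|f|$ and
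\begin{align*}
\omega(f,\rho)&:=\max\,\{\,|f(x)-f(x')|:\ x,x'\in S,\ N(x-x')\leq\rho\,\}\,,\\
E_t(f)&:=\inf\,\{\,\Vert f-h\Vert_S:\ h\in\cH_t\,\}\,.
\end{align*}
We say that $f$ \emph{has the parity of $t$} if $f(-x)=(-1)^tf(x)$ on $S$.

\medskip
\paragraph{Normalization.}
These quantities are invariant under linear changes of variables. By John's theorem \cite{john}, a linear image of $K$ contains the Euclidean unit ball and lies in the ball of radius $\sqrt n$. So we assume that
\begin{equation}\label{john}
N(x)\,\leq\,|x|\,\leq\,\sqrt n\,N(x)\,,\qquad\forall x\in\R^n\,.
\end{equation}
Except in Section \ref{sec:lower}, the letters $c,C$ denote positive constants that depend only on $n$ and may change from line to line. Likewise, ``$t$ large'' means $t\geq t_0$ with $t_0$ depending only on $n$.

\medskip
\paragraph{Christoffel function.}
Let $\bv_t(x)$ be the vector of the $s(t):=\binom{n+t-1}{t}$ monomials of degree exactly $t$. A linear functional $\phi$ on $\cH_{2t}$ has moment matrix $\M_t(\phi):=\phi(\bv_t\bv_t^T)$. When this matrix is positive definite (written $\M_t(\phi)\succ0$), the Christoffel function $\Lambda^\phi_t$ is defined by
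\[
\Lambda^\phi_t(x)^{-1}\,:=\,\bv_t(x)^T\M_t(\phi)^{-1}\bv_t(x)\,.
\]
It does not depend on the choice of a basis of $\cH_t$.

\subsection{Brief summary of the argument}
Section \ref{sec:prelim} provides SOS forms $p_i$ of degree $2j$, with $j$ a small multiple of $t$, such that the functions $p_i/|x|^{2j}$ are a partition of unity at scale $1/t$. In Section \ref{sec:logdet} we attach to each $a\in S$ a form $F_a\in\cH_t$ that is bounded on $S$, close to $1$ within a distance of order $(\log t)/t$ from $a$, and \emph{divisible} by $|x|^{2j}$. Because of this divisibility,
\[
\sum_i f(a_i)\,\frac{p_i}{|x|^{2j}}\,F_{a_i}
\]
is a form of degree $t$. In Section \ref{sec:asymptotic} we check that it satisfies \eqref{intro-rate}. The lower bound is in Section \ref{sec:lower}.

\subsection{Two preliminary results}\label{sec:prelim}
The first result is a localized version of \eqref{pell} on the sphere. It uses a kernel of Jackson type, a classical device in spherical approximation (see e.g. \cite{newman-shapiro}). For unit vectors $e,u$, let $d(e,u):=\min(|e-u|,|e+u|)$.

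\begin{lemma}\label{partition}
Let $k\geq1$ be an integer and $j:=n(k-1)$. There are finitely many unit vectors $u_i$ and SOS forms $p_i\in\cH_{2j}$ such that
\begin{equation}\label{eq:partition}
\sum_ip_i(x)\,=\,|x|^{2j}\quad\forall x\in\R^n\,,\qquad
\sum_ip_i(e)\,d(e,u_i)\,\leq\,\frac Ck\quad\mbox{if }|e|=1\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $\sigma$ be the uniform probability measure on the unit sphere. As $U_{k-1}$ has the parity of $k-1$, the function
\[
V_u(x)\,:=\,|x|^{k-1}\,U_{k-1}(\la x,u\ra/|x|)
\]
is a form of degree $k-1$ in $x$. By rotation invariance, $\int V_u(x)^{2n}d\sigma(u)=Z\,|x|^{2j}$ for some $Z>0$.

Fix a unit vector $e$ and write $\la e,u\ra=\cos\theta$. Under $\sigma$, the density of $\theta\in[0,\pi]$ is proportional to $\sin^{n-2}\theta$. We have $V_u(e)=\sin (k\theta)/\sin\theta$, which is at least $2k/\pi$ for $\theta\leq\pi/(2k)$. Hence $Z\geq c\,k^{n+1}$. Next, $|V_u(e)|\leq k$, and Pell's equation \eqref{pell} gives $|V_u(e)|\leq1/\sin\theta$. Since $d(e,u)\leq\sqrt2\,\sin\theta$,
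\[
\int V_u(e)^{2n}\,d(e,u)\,d\sigma(u)\,\leq\,C\int_0^{\pi/2}\min(k,1/\theta)^{2n}\,\theta^{n-1}\,d\theta\,\leq\,C\,k^n\,\leq\,\frac{CZ}{k}\,.
\]
Split the sphere into finitely many nonempty Borel sets $\Omega_i$ of diameter at most $1/k$, pick $u_i\in\Omega_i$, and let $p_i:=Z^{-1}\int_{\Omega_i}V_u^{2n}\,d\sigma(u)$. Each $p_i$ has a positive semidefinite Gram matrix, so it is an SOS. As $d(e,u_i)\leq d(e,u)+1/k$ for $u\in\Omega_i$, we obtain \eqref{eq:partition}.
\end{proof}

The second result will let us absorb the denominator $|x|^{2j}$.

\begin{lemma}\label{divisible}
Let $y\in K^\circ$ and $\ell(x):=\la y,x\ra$. Let $m,j$ be integers with $0\leq j\leq r:=\lfloor m/2\rfloor$. There is a form $\ell_{m,j}\in\cH_m$, divisible by $|x|^{2j}$, such that
\[
\Vert\ell^m-\ell_{m,j}\Vert_S\,\leq\,(4n)^j\,e^{-r/(4n)}\,.
\]
\end{lemma}

\begin{proof}
Let $b(x):=|x|^2/(2n)$. On $S$ we have $|\ell|\leq1$ and, by \eqref{john}, $1/(2n)\leq b\leq1/2$. Therefore $|\ell^2-b|\leq\vartheta:=1-1/(2n)$ on $S$. Expand $\ell^{2r}=(b+(\ell^2-b))^r$ and keep the terms divisible by $b^j$:
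\[
\ell_{m,j}\,:=\,\ell^{m-2r}\sum_{i=j}^r\binom ri\,b^i\,(\ell^2-b)^{r-i}\,.
\]
For $i<j$ we have $b^i\leq1\leq(4n)^{j-i}$ on $S$. Hence
\[
\Vert\ell^m-\ell_{m,j}\Vert_S\,\leq\,(4n)^j\sum_{i=0}^r\binom ri(4n)^{-i}\vartheta^{r-i}\,=\,(4n)^j\Big(1-\frac1{4n}\Big)^r\,,
\]
which gives the result.
\end{proof}

\subsection{A convex optimization problem and local forms}\label{sec:logdet}
Let $Y\subset\R^n$ be compact and convex with nonempty interior. Consider the problem
\begin{equation}\label{primal}
\max_\mu\ \log\det\M(\mu)\,,\qquad\M(\mu)\,:=\,\int_Y\begin{pmatrix}1&y^T\\y&yy^T\end{pmatrix}d\mu(y)\,,
\end{equation}
over probability measures $\mu$ on $Y$. This is the $D$-optimal design problem of degree one, the counterpart for measures of the $\log\det$ problem in \cite{lasserre}. The next lemma is classical \cite{john,kw}, and we include its short proof.

\begin{lemma}\label{chart}
There are $y_0\in Y$ and a symmetric matrix $\A\succ0$ such that the function $\psi(v):=\max_{y\in Y}\la\A^{-1}(y-y_0),v\ra$ satisfies
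\begin{equation}\label{psi}
|v|\,\leq\,\psi(v)\,\leq\,n\,|v|\,,\qquad|\psi(v)-\psi(v')|\,\leq\,n\,|v-v'|\,,\qquad\forall v,v'\in\R^n\,.
\end{equation}
\end{lemma}

\begin{proof}
The matrices $\M(\mu)$ form a compact set that contains a positive definite matrix. So \eqref{primal} has a solution $\mu$, and $\M(\mu)\succ0$. Let $y_0\in Y$ be the mean of $\mu$ and $\Sigma\succ0$ its covariance matrix. For $y\in Y$, differentiate the criterion at $\mu$ in the direction of the Dirac measure at $y$. This bounds the reciprocal of the degree-one Christoffel function of $\mu$:
\[
1+(y-y_0)^T\Sigma^{-1}(y-y_0)\,=\,(1,y^T)\,\M(\mu)^{-1}(1,y^T)^T\,\leq\,n+1\,.
\]
With $\A:=(\Sigma/n)^{1/2}$ we get $|\A^{-1}(y-y_0)|\leq n$ on $Y$. This yields the upper bound and the Lipschitz bound in \eqref{psi}.

Next, let $|v|=1$ and $\zeta(y):=\la\A^{-1}(y-y_0),v\ra$. Then $\int\zeta\,d\mu=0$, $\int\zeta^2d\mu=n$, and $-n\leq\zeta\leq\psi(v)$ on $Y$. Therefore
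\[
0\,\leq\,\int(\psi(v)-\zeta)(\zeta+n)\,d\mu\,=\,n\,\psi(v)-n\,,
\]
that is, $\psi(v)\geq1$.
\end{proof}

When $Y$ is a cap of $K^\circ$, Lemma \ref{chart} reduces the local approximation of $N^t$ to the following statement, whose constants do not depend on $\psi$.

\begin{lemma}\label{weighted}
Let $t$ be large, let $\psi:\R^n\to\R$ satisfy \eqref{psi}, and let $w:=(1+\psi/t)^t$. There is a real polynomial $P$ of degree at most $\sqrt t$ such that
\[
|P(v)|\,\leq\,2\,w(v)\quad\forall v\in\R^n\,,\qquad|P(v)-w(v)|\,\leq\,\frac{C}{\log t}\,w(v)\quad\mbox{if }|v|\leq\log t\,.
\]
\end{lemma}

The proof is independent of the rest of the paper and is given in Section \ref{appendix}. From now on, let
\[
\delta\,:=\,\frac{\log t}{4t}\,,\qquad\gamma\,:=\,\frac1{24\,n\log(4n)}\,.
\]
Note that $\delta\leq1/4$.

\begin{proposition}\label{local}
Let $t$ be large and let $j$ be an integer with $0\leq j\leq\gamma t$. For every $a\in S$ there is a form $F_a\in\cH_t$, divisible by $|x|^{2j}$, such that $\Vert F_a\Vert_S\leq3$ and
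\begin{equation}\label{eq:local}
|F_a(x)-1|\,\leq\,\frac C{\log t}\qquad\mbox{for all $x\in S$ with }N(x-a)\leq\delta\,.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the cap.} Let
\[
Y\,:=\,\{\,y\in K^\circ:\ \la y,a\ra\geq1-\delta\,\}\,.
\]
This set is compact and convex. It has nonempty interior because $K^\circ$ is a convex body on which $\la\cdot,a\ra$ attains the value $1$. Take $y_0,\A,\psi$ from Lemma \ref{chart} and let $\ell(x):=\la y_0,x\ra$. Then
\begin{equation}\label{cap}
\ell(x)+\psi(\A x)\,=\,\max_{y\in Y}\,\la y,x\ra\,\leq\,N(x)\,,\qquad\forall x\in\R^n\,.
\end{equation}
Equality holds in \eqref{cap} if $x\in S$ and $N(x-a)\leq\delta$. Indeed, choose $y\in K^\circ$ with $\la y,x\ra=1$. Then $\la y,a\ra\geq1-N(x-a)\geq1-\delta$, so $y\in Y$. Moreover, since $y_0\in Y$,
\begin{equation}\label{ell}
\ell(x)\,\geq\,1-2\delta\qquad\mbox{for all $x\in\R^n$ with }N(x-a)\leq\delta\,.
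\end{equation}

\emph{Step 2: a first form.} Take $w$ and $P$ from Lemma \ref{weighted}, let $D:=\lfloor\sqrt t\rfloor$, and define
\[
Q(x)\,:=\,\ell(x)^D\,P\Big(\frac{t\,\A x}{\ell(x)}\Big)\,\in\,\cH_D\,,\qquad F\,:=\,\ell^{\,t-D}\,Q\,\in\,\cH_t\,.
\]
If $\ell(x)>0$ and $v:=t\A x/\ell(x)$, then by positive homogeneity of $\psi$,
\begin{equation}\label{F}
F(x)\,=\,\frac{P(v)}{w(v)}\,\big(\ell(x)+\psi(\A x)\big)^t\,.
\end{equation}
By \eqref{cap}, $|F|\leq2N^t$ on the half-space $\{\ell>0\}$. By parity and continuity this holds on all of $\R^n$.

Now let $x\in S$ with $N(x-a)\leq\delta$. Then $\ell(x)+\psi(\A x)=1$, and by \eqref{psi} and \eqref{ell},
\[
|v|\,\leq\,\psi(v)\,=\,t\,\frac{1-\ell(x)}{\ell(x)}\,\leq\,\frac{2t\delta}{1-2\delta}\,\leq\,4t\delta\,=\,\log t\,.
\]
So \eqref{F} and Lemma \ref{weighted} give $|F(x)-1|\leq C/\log t$.

\emph{Step 3: a bound on $Q$.} If $|x-a|\leq\delta$ then $N(x-a)\leq\delta$, and so by \eqref{ell},
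\[
|Q(x)|\,\leq\,2\Big(\frac{1+\delta}{1-2\delta}\Big)^t\,\leq\,2\,e^{5t\delta}\,=\,2\,t^{5/4}\,.
\]
By Chebyshev's inequality, a univariate polynomial of degree at most $D$ that is bounded by $1$ on $[-\delta,\delta]$ is bounded by $|T_D(s/\delta)|\leq(2|s|/\delta)^D$ for $|s|\geq\delta$. We apply this on each line through $a$. As $|x-a|\leq2\sqrt n$ on $S$, for large $t$ we get
\[
\Vert Q\Vert_S\,\leq\,2\,t^{5/4}\,(4\sqrt n/\delta)^D\,\leq\,t^{2\sqrt t}\,.
\]

\emph{Step 4: divisibility.} For large $t$ we have $\lfloor(t-D)/2\rfloor\geq t/3\geq j$. With the notation of Lemma \ref{divisible}, let $F_a:=\ell_{t-D,j}\,Q$. This is a form of degree $t$ divisible by $|x|^{2j}$. For large $t$,
\[
\Vert F-F_a\Vert_S\,\leq\,t^{2\sqrt t}\,(4n)^{\gamma t}\,e^{-t/(12n)}\,=\,t^{2\sqrt t}\,e^{-t/(24n)}\,\leq\,\frac1t\,.
\]
Together with Step 2, this completes the proof.
\end{proof}

\subsection{An asymptotic result}\label{sec:asymptotic}
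We now glue the forms $F_a$ with the partition of unity of Lemma \ref{partition}.

\begin{thm}\label{main}
For each $n\geq2$ there is a constant $C$ with the following property. Let $S$ be the boundary of an origin-symmetric convex body of $\R^n$, let $t\geq2$, and let $f\in\mathscr{C}(S)$ have the parity of $t$. Then
\[
E_t(f)\,\leq\,C\,\Big(\omega(f,1/t)+\frac{\Vert f\Vert_S}{\log t}\Big)\,.
\]
\end{thm}

\begin{proof}
Since $E_t(f)\leq\Vert f\Vert_S$, we may assume that $t$ is large. Apply Lemma \ref{partition} with $k:=\lfloor\gamma t/n\rfloor$, so that $k\geq ct$ and $j=n(k-1)\leq\gamma t$. Let $\Pi(u):=u/N(u)$ be the radial projection of the unit sphere onto $S$. By \eqref{john}, for unit vectors $u,u'$,
\begin{equation}\label{radial}
N(\Pi(u)-\Pi(u'))\,\leq\,\frac{2\,N(u-u')}{N(u)}\,\leq\,2\sqrt n\,|u-u'|\,.
\end{equation}
With $a_i:=\Pi(u_i)$ and $F_{a_i}$ as in Proposition \ref{local}, define
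\[
h\,:=\,\sum_if(a_i)\,p_i\,\frac{F_{a_i}}{|x|^{2j}}\,\in\,\cH_t\,.
\]
Fix $x\in S$, and let $e:=x/|x|$, $\chi_i:=p_i(e)$ and $d_i:=d(e,u_i)$. By \eqref{eq:partition},
\begin{equation}\label{weights}
\chi_i\geq0\,,\qquad\sum_i\chi_i=1\,,\qquad\sum_i\chi_i\,t\,d_i\leq C\,,
\end{equation}
and $h(x)=\sum_i\chi_if(a_i)F_{a_i}(x)$.

Choose $\varepsilon_i=\pm1$ with $|\varepsilon_ie-u_i|=d_i$, and let $x^{(i)}:=\varepsilon_ix=\Pi(\varepsilon_ie)$. As $f$ and $F_{a_i}$ have the same parity,
\begin{align}
|f(a_i)F_{a_i}(x)-f(x)|&=|f(a_i)F_{a_i}(x^{(i)})-f(x^{(i)})|\nonumber\\
&\leq\Vert f\Vert_S\,|F_{a_i}(x^{(i)})-1|+|f(a_i)-f(x^{(i)})|\,.\label{split}
\end{align}
For the first term, use \eqref{eq:local} if $N(x^{(i)}-a_i)\leq\delta$, and $\Vert F_{a_i}-1\Vert_S\leq4$ otherwise. In both cases, by \eqref{radial},
\[
|F_{a_i}(x^{(i)})-1|\,\leq\,\frac C{\log t}+\frac{4\,N(x^{(i)}-a_i)}{\delta}\,\leq\,\frac{C\,(1+t\,d_i)}{\log t}\,.
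\]
For the second term, the shortest arc of the sphere from $\varepsilon_ie$ to $u_i$ has length at most $\pi d_i/2$. By \eqref{radial}, its image under $\Pi$ is a path in $S$ from $x^{(i)}$ to $a_i$, of $N$-length at most $\pi\sqrt n\,d_i$. Cutting this path into pieces of $N$-length at most $1/t$ yields
\[
|f(a_i)-f(x^{(i)})|\,\leq\,(1+\pi\sqrt n\,t\,d_i)\,\omega(f,1/t)\,.
\]
Finally, multiply \eqref{split} by $\chi_i$, sum over $i$, and use \eqref{weights}.
\end{proof}

\begin{coro}[Kro\'o's conjecture]\label{kroo}
For every $f\in\mathscr{C}(S)$ there are forms $h_t\in\cH_t$, $t\geq2$, such that
\[
\Vert f-h_t-h_{t+1}\Vert_S\,\leq\,C\,\Big(\omega(f,1/t)+\frac{\Vert f\Vert_S}{\log t}\Big)\,,\qquad\forall t\geq2\,.
\]
In particular, $h_t+h_{t+1}\to f$ uniformly on $S$.
\end{coro}

\begin{proof}
The function $(f(x)+(-1)^tf(-x))/2$ has the parity of $t$, and its norm and modulus of continuity do not exceed those of $f$. Let $h_t$ be a best approximation to it from $\cH_t$, and apply Theorem \ref{main}.
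\end{proof}

We can now return to Pell's equation. The passage from an SOS to a Christoffel function below is Nesterov's duality \cite{nesterov}, used as in \cite{lasserre}.

\begin{coro}\label{asymptotic-pell}
For large $t$ there is a linear functional $\phi$ on $\cH_{2t}$ such that $\M_t(\phi)\succ0$ and
\begin{equation}\label{eq:asymptotic-pell}
\Big|\,\frac1{s(t)}\,\Lambda^\phi_t(x)^{-1}-1\,\Big|\,\leq\,\frac C{\log t}\,,\qquad\forall x\in S\,.
\end{equation}
Moreover, there is an SOS form $p\in\cH_{2t}$ such that
\begin{equation}\label{eq:norm}
N(x)\,\leq\,p(x)^{1/2t}\,\leq\,\Big(1+\frac C{t\log t}\Big)\,N(x)\,,\qquad\forall x\in\R^n\,.
\end{equation}
\end{coro}

\begin{proof}
If $t$ is even, consider the single function $f_1:=1$. If $t$ is odd, consider the functions $f_i(x):=x_i/|x|$, $1\leq i\leq n$. In both cases $\sum_if_i^2=1$, each $f_i$ has the parity of $t$, and $\omega(f_i,1/t)\leq C/t$. Theorem \ref{main} provides $g_i\in\cH_t$ with $\Vert f_i-g_i\Vert_S\leq C/\log t$. For sufficiently small $\varepsilon>0$, the form
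\[
q\,:=\,\sum_ig_i^2+\varepsilon\,\bv_t^T\bv_t
\]
has a positive definite Gram matrix, and $\eta:=\Vert q-1\Vert_S\leq C/\log t$. For large $t$ we have $\eta\leq1/2$, and $p:=q/(1-\eta)$ satisfies \eqref{eq:norm} by homogeneity.

Next, maximize $\log\det\bG$ on the compact set $\{\bG\succeq0:\bv_t^T\bG\bv_t=s(t)\,q\}$. The maximizer $\bG$ is positive definite. By optimality, $\mathrm{tr}(\bG^{-1}\bX)=0$ for every symmetric $\bX$ with $\bv_t^T\bX\bv_t=0$. Hence $\phi(\bv_t^T\bX\bv_t):=\mathrm{tr}(\bG^{-1}\bX)$ defines a linear functional on $\cH_{2t}$, and $\M_t(\phi)=\bG^{-1}$. So $(\Lambda^\phi_t)^{-1}=s(t)\,q$, which gives \eqref{eq:asymptotic-pell}.
\end{proof}

\subsection{A matching lower bound}\label{sec:lower}
In this section the constants may depend on $K$.

\begin{thm}\label{lower}
Suppose that $K$ has two distinct supporting hyperplanes at some point $a\in S$. Then there is $c>0$ such that $E_t(1)\geq c/\log t$ for all sufficiently large even $t$.
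\end{thm}

\begin{proof}
There are $y_1\neq y_2$ in $K^\circ$ with $\la y_1,a\ra=\la y_2,a\ra=1$. They are linearly independent, so we can choose $b\in\R^n$ with $\la y_1,b\ra=1$ and $\la y_2,b\ra=-1$. With $\beta:=N(b)\geq1$,
\[
1+|s|\,\leq\,N(a+sb)\,\leq\,1+\beta|s|\,,\qquad\forall s\in\R\,.
\]
Let $t\geq\beta$ be such that $L:=\log t\geq2$. Let $h\in\cH_t$ and $E:=\Vert1-h\Vert_S$. We may assume that $E\leq1/L$. Define $p(z):=h(a+zb/t)$ and $w(s):=N(a+sb/t)^t$. Then for real $s$,
\begin{equation}\label{line}
|p(s)-w(s)|\,\leq\,E\,w(s)\,,\qquad1+|s|\,\leq\,w(s)\,\leq\,(1+\beta|s|/t)^t\,.
\end{equation}

We first bound $p$ on the half-disc $\Delta:=\{|z|\leq1,\ \mathrm{Im}\,z\geq0\}$. Let $z=\xi+i\eta\in\Delta$ with $\eta>0$. The Poisson inequality for polynomials and \eqref{line} give
\[
\log|p(z)|\,\leq\,\int_\R\frac{\log|p(\xi+\eta s)|}{\pi(1+s^2)}\,ds\,\leq\,\log2+\beta+t\int_\R\frac{\log(1+\beta\eta|s|/t)}{\pi(1+s^2)}\,ds\,.
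\]
For $0<\rho\leq1$, splitting the integral at $|s|=1/\rho$ shows that
\[
\int_\R\frac{\log(1+\rho|s|)}{1+s^2}\,ds\,\leq\,C\rho\,\log(e/\rho)\,.
\]
Take $\rho=\beta\eta/t$ and use $\eta\log(e/\eta)\leq1$. We obtain a constant $C_1$ such that
\[
|p(z)|\,\leq\,C_1\,e^{C_1L\,\mathrm{Im}\,z}\,,\qquad\forall z\in\Delta\,.
\]

Next, consider the function
\[
\Phi(z)\,:=\,\frac{(p(z)-1)\,e^{iC_1Lz}}{z+i/L}\,,
\]
which is holomorphic near $\Delta$. On the circular part of $\partial\Delta$ we have $|z+i/L|\geq1$, so $|\Phi|\leq C_1+1$. On $[-1,1]$, \eqref{line} gives $|p(s)-1|\leq e^\beta(1/L+\beta|s|)$, so $|\Phi|\leq C$. By the maximum principle, $|\Phi|\leq C$ on $\Delta$. As $p$ has real coefficients, there is $C_2\geq1$ such that
\[
|p(z)-1|\,\leq\,C_2/L\qquad\mbox{whenever }|z|\leq1/L\,.
\]

The function $p(z)+p(-z)-2p(0)$ is bounded by $4C_2/L$ on this disc and vanishes to order at least two at $0$. By Schwarz's lemma, for $0<\tau\leq1$,
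\[
p(\tau/L)+p(-\tau/L)-2p(0)\,\leq\,4C_2\,\tau^2/L\,.
\]
On the other hand, by \eqref{line} and $E\leq1/2$, the left-hand side is at least
\[
2(1-E)(1+\tau/L)-2(1+E)\,\geq\,\tau/L-4E\,.
\]
The choice $\tau:=1/(8C_2)$ yields $E\geq1/(64\,C_2L)$.
\end{proof}

\begin{remark}
For such a body $K$, the order in \eqref{eq:asymptotic-pell} is therefore optimal. So is the order in \eqref{eq:norm}, even among forms that are not SOS. Indeed, if $p\in\cH_{2t}$ and $N^{2t}\leq p\leq(1+\eta)^{2t}N^{2t}$, then $E_{2t}(1)\leq(1+\eta)^{2t}-1$, which forces $\eta\geq c/(t\log t)$.
\end{remark}

\section{Examples on some particular surfaces $S$}

\subsection*{On the Euclidean sphere}
Here $E_{2t}(1)=0$, as $|x|^{2t}=1$ on $S$. For $n=2$, the restrictions of the forms of degree $t$ are the trigonometric polynomials of degree at most $t$ whose frequencies have the parity of $t$. The term $\omega(f,1/t)$ of Theorem \ref{main} is then the one in Jackson's classical theorem, so its order cannot be improved either.

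\subsection*{On the box and other polytopes}
Density is due to Varj\'u \cite{varju}. Theorems \ref{main} and \ref{lower} show that $E_{2t}(1)$ has exact order $1/\log t$. The upper bound does not depend on the number of facets.

\subsection*{On the spectral norm ball}
Let $K$ be the set of real $m\times m$ matrices of operator norm at most $1$, with $m\geq3$. The functionals of $K^\circ$ that support $K$ at the identity are given by the positive semidefinite matrices of trace one. So $K$ is neither smooth nor a polytope, and the results quoted in the introduction do not apply. Corollary \ref{kroo} gives density, and again $E_{2t}(1)$ has exact order $1/\log t$.

\subsection*{Varying weights on $\R^{n-1}$}
Let $N$ be any norm on $\R^n$ and let $W(z):=1/N(z,1)$, $z\in\R^{n-1}$. Then every continuous $f:\R^{n-1}\to\R$ that vanishes at infinity is a uniform limit of weighted polynomials $W^tq_t$ with $\deg q_t\leq t$. To see this, transport $f$ to $S\cap\{x_n>0\}$ by the map $z\mapsto W(z)\,(z,1)$. Extend it by $0$ on $S\cap\{x_n=0\}$, and to the rest of $S$ with the parity of $t$. Then apply Theorem \ref{main} and take $q_t(z):=h(z,1)$, where $h\in\cH_t$ is a best approximation.

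\subsection{Discussion}
Two questions remain. The first is the dependence on the dimension. We have not tracked it, and it would be useful to have a single estimate that contains both \eqref{eq:norm} and the bound of \cite{barvinok}.

The second concerns the functional $\phi$ in \eqref{eq:asymptotic-pell}. We do not claim that it has a representing measure. In view of the exact identities in \cite{lasserre}, one may ask for which surfaces $\phi$ can be chosen to be a measure on $S$, and when this measure can be chosen independently of $t$.

\section{Appendix}\label{appendix}

Throughout this section $t$ is large, $D:=\lfloor\sqrt t\rfloor$, and $\lambda:=(\log t)/16$.

The logarithm in Theorem \ref{main} comes from the next lemma: under a weight comparable to $e^{-|s|}$ near the origin, polynomials of degree $D$ reproduce frequencies up to order $\log D$. For the weight $e^{-|s|}$ itself, this logarithmic scale goes back to Freud, Giroux and Rahman \cite{fgr}. The generating function used below is of Meixner--Pollaczek type; see \cite{bizeul-klartag} for a related use.

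\begin{lemma}\label{exponential}
There is a univariate polynomial $q$ with complex coefficients, of degree at most $D$, such that
\[
|e^{i\lambda s}-q(s)|\,\leq\,e^{-t^{1/5}}\,(1+|s|/t)^t\,,\qquad\forall s\in\R\,.
\]
\end{lemma}

\begin{proof}
For $s\in\R$ and $|z|<1$, write
\[
\exp\Big(\frac{is}4\,\log\frac{1+z}{1-z}\Big)\,=\,\sum_{k\geq0}P_k(s)\,z^k\,.
\]
The logarithm vanishes at $z=0$, so $P_k$ is a polynomial of degree at most $k$. On the circle $|z|=r<1$, the imaginary part of the logarithm is at most $2\arctan r\leq2r$ in absolute value. Cauchy's estimate gives
\begin{equation}\label{cauchy}
|P_k(s)|\,\leq\,r^{-k}\,e^{r|s|/2}\,,\qquad0<r\leq1\,,
\end{equation}
where the case $r=1$ follows by taking a limit.

Let $z_0:=(t^{1/4}-1)/(t^{1/4}+1)$. At $z=z_0$ the series sums to $e^{i\lambda s}$, and $1-z_0\geq t^{-1/4}$. Define $q(s):=\sum_{k=0}^DP_k(s)\,z_0^k$.

If $|s|\leq t$, then $e^{|s|/2}\leq2^{|s|}\leq(1+|s|/t)^t$. By \eqref{cauchy} with $r=1$,
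\[
\frac{|e^{i\lambda s}-q(s)|}{(1+|s|/t)^t}\,\leq\,\frac{z_0^{D+1}}{1-z_0}\,\leq\,t^{1/4}\,e^{-t^{1/4}}\,.
\]
If $|s|>t$, then \eqref{cauchy} with $r=t/|s|$ gives $|P_k(s)|\leq(|s|/t)^{t/2}e^{t/2}$ for $k\leq D\leq t/2$. Since $(1+|s|/t)^t\geq2^t(|s|/t)^{t/2}$,
\[
\frac{|e^{i\lambda s}-q(s)|}{(1+|s|/t)^t}\,\leq\,(D+2)\Big(\frac{\sqrt e}2\Big)^t\,.
\]
Both bounds are smaller than $e^{-t^{1/5}}$ for large $t$.
\end{proof}

We also need a band-limited kernel with fast decay, given by a classical construction \cite{ingham}. We write $\hat g(\xi):=\int g(v)\,e^{-i\la\xi,v\ra}dv$.

\begin{lemma}\label{kernel}
There is a probability density $\kappa$ on $\R^n$ such that $\hat\kappa$ vanishes outside the unit ball and $\kappa(u)\leq C\,e^{-c|u|^{3/4}}$ for all $u\in\R^n$.
\end{lemma}

\begin{proof}
Let $\alpha_m:=\alpha\,m^{-4/3}$, where $\alpha>0$ is chosen so that $2\sum_{m\geq1}\alpha_m=n^{-1/2}$. Define
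\[
\kappa_1(s)\,:=\,\prod_{m\geq1}\Big(\frac{\sin\alpha_ms}{\alpha_ms}\Big)^2\,.
\]
This is the characteristic function of a sum of independent uniform random variables, and the sum takes its values in $[-n^{-1/2},n^{-1/2}]$. All factors lie in $[0,1]$, and those with $m\leq(\alpha|s|/e)^{3/4}$ are at most $e^{-2}$. Hence $0\leq\kappa_1(s)\leq Ce^{-c|s|^{3/4}}$. By Fourier inversion, $\hat\kappa_1$ vanishes outside $[-n^{-1/2},n^{-1/2}]$. Take for $\kappa$ the function $\prod_{i=1}^n\kappa_1(u_i)$ divided by its integral.
\end{proof}

\begin{proof}[Proof of Lemma \ref{weighted}]
By \eqref{psi}, the function $\log w$ is $n$-Lipschitz and
\begin{equation}\label{w}
1\,\leq\,(1+|v|/t)^t\,\leq\,w(v)\,\leq\,e^{n|v|}\,.
\end{equation}

\emph{Step 1: truncation.} Let $R:=1+\log t$, so that $R\leq25\lambda$ for large $t$. Define
\[
g(v)\,:=\,w(v)\,\min\big(1,\max(0,R-|v|)\big)\,.
\]
Then $0\leq g\leq w$, with $g(v)=w(v)$ if $|v|\leq\log t$, and $g(v)=0$ if $|v|\geq R$. It suffices to find a real polynomial $P$ of degree at most $D$ such that
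\begin{equation}\label{goal}
|P-g|\,\leq\,\frac{C}{\log t}\,w\qquad\mbox{on }\R^n\,.
\end{equation}

Fix $v,u\in\R^n$. The function $s\mapsto g(v+su)$ is Lipschitz on $[0,1]$. Almost everywhere, its derivative is zero if $|v+su|\geq R$, and is at most $(n+1)\,|u|\,w(v+su)$ in absolute value if $|v+su|<R$. In the latter case we have both $w(v+su)\leq e^{n|u|}w(v)$ and, by \eqref{w}, $w(v+su)\leq e^{nR}\leq e^{nR}w(v)$. As $\min(|u|,R)\leq\sqrt{R|u|}$,
\begin{equation}\label{increment}
|g(v+u)-g(v)|\,\leq\,(n+1)\,|u|\,e^{n\sqrt{R|u|}}\,w(v)\,.
\end{equation}

\emph{Step 2: smoothing.} With $\kappa$ as in Lemma \ref{kernel}, let
\[
G(v)\,:=\,\int g(v-u/\lambda)\,\kappa(u)\,du\,.
\]
By \eqref{increment} and $R\leq25\lambda$,
\begin{equation}\label{smoothing}
|G(v)-g(v)|\,\leq\,\frac{n+1}\lambda\,w(v)\int|u|\,e^{5n\sqrt{|u|}}\,\kappa(u)\,du\,\leq\,\frac C{\log t}\,w(v)\,.
\end{equation}
The integral is finite because $3/4>1/2$.

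\emph{Step 3: passing to a polynomial.} By Fourier inversion,
\[
G(v)\,=\,\int_{|\xi|\leq1}\Gamma(\xi)\,e^{i\lambda\la\xi,v\ra}\,d\xi\,,\qquad\Gamma(\xi)\,:=\,\Big(\frac\lambda{2\pi}\Big)^n\,\hat g(\lambda\xi)\,\hat\kappa(\xi)\,.
\]
We have $|\hat\kappa|\leq1$ and $|\hat g|\leq\int g\leq C R^ne^{nR}$. Hence $\int|\Gamma|\leq t^{n+1}$ for large $t$. With $q$ as in Lemma \ref{exponential}, define
\[
P(v)\,:=\,\mathrm{Re}\int_{|\xi|\leq1}\Gamma(\xi)\,q(\la\xi,v\ra)\,d\xi\,.
\]
This is a real polynomial of degree at most $D$. Since $G$ is real and $|\la\xi,v\ra|\leq|v|$, Lemma \ref{exponential} and \eqref{w} give, for large $t$,
\[
|P(v)-G(v)|\,\leq\,t^{n+1}\,e^{-t^{1/5}}\,(1+|v|/t)^t\,\leq\,\frac{w(v)}t\,.
\]
Combined with \eqref{smoothing}, this proves \eqref{goal}.
\end{proof}

\end{document}
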